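\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Alph{maincor}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\V}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Unique asymptotic cones and the Milnor conjecture]{Unique asymptotic cones, volume growth and the Milnor conjecture}
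\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete noncompact manifold with nonnegative Ricci curvature. We study which conditions at infinity force $\pi_1(M)$ to be finitely generated.

Our first main result is that uniqueness of the asymptotic cone suffices. Nothing is assumed about the shape of the cone or about the volume growth. We then obtain the same conclusion when some normal cover of $M$, for example the universal cover, has a unique asymptotic cone.

Finally, for every function $\omega\to\infty$ we construct a $4$-manifold with positive Ricci curvature and infinitely generated fundamental group whose balls have volume at most $R^2\omega(R)$ for all large $R$, and at most $R\,\omega(R)$ along a sequence of radii.
\end{abstract}

\maketitle

\section{Introduction}

Milnor \cite{Milnor} conjectured that an open (complete and noncompact) $n$-manifold $M$ with $\Ric\geq0$ has a finitely generated fundamental group. This is true for $n\leq3$ \cite{Liu}. Bru\`e--Naber--Semola \cite{BNS7,BNS6} disproved it for $n\geq6$, and Wu--Yan \cite{WuYan} disproved it for $n=4,5$. It remains to understand what a counterexample must look like at infinity.

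An \emph{asymptotic cone} of $M$ is a pointed Gromov--Hausdorff limit $(X,x)$ of a sequence $(r_i^{-1}M,p)$ with $r_i\to\infty$. We say that the cone is \emph{unique} if all such limits are isometric as pointed metric spaces. Following Ye \cite{Ye}, we measure volume growth by
$$\mathrm{IV}(M)=\liminf_{R\to\infty}\frac{\log\V B_R(p)}{\log R},\qquad
\mathrm{SV}(M)=\limsup_{R\to\infty}\frac{\log\V B_R(p)}{\log R}.$$

Several criteria for finite generation restrict the shape of the cones. Sormani \cite{Sormani} proved that $\pi_1(M)$ is finitely generated if the base point of every asymptotic cone is a pole, meaning that every point lies on a ray from it. Pan \cite{Pan} obtained the same conclusion when all asymptotic cones of the universal cover are metric cones whose maximal Euclidean factors have the same dimension. Huang \cite{Huang24} treated a polar version of this condition. More recently, Ye combined uniqueness with small volume growth.

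\begin{thm}[{\cite[Corollary B]{Ye}}]\label{Ye}
Let $M$ be an open manifold with $\Ric\geq0$ and a unique asymptotic cone $X$. If $\mathrm{IV}(M)=1$, or if $\mathrm{IV}(M)<2$ and $X$ is a metric cone, then $\pi_1(M)$ is finitely generated.
\end{thm}

Under these hypotheses $X$ is a line or a ray, so Sormani's criterion applies. In general, a unique asymptotic cone need not be a metric cone, its base point need not be a pole, and its Hausdorff dimension need not be an integer \cite{PanWei}. This leads to the following problem.

\begin{problem}\label{problem}
Does uniqueness of the asymptotic cone alone imply that $\pi_1(M)$ is finitely generated? Does $\mathrm{IV}(M)=1$ alone imply it?
\end{problem}

Call a pointed metric space $(X,x)$ \emph{self-similar} if $(\lambda X,x)$ is isometric to $(X,x)$ for every $\lambda>0$. The set of asymptotic cones is invariant under rescaling, so a unique cone is self-similar. Our first main result answers the first question affirmatively.

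\begin{mainthm}\label{A}
Let $M$ be an open manifold with $\Ric\geq0$. If $M$ has a unique asymptotic cone, or more generally if every asymptotic cone of $M$ is self-similar, then $\pi_1(M)$ is finitely generated.
\end{mainthm}

The proof shows that the cones of a counterexample must differ by a definite amount.

\begin{maincor}\label{gap}
There is $\epsilon(n)>0$ with the following property. If $M^n$ is an open manifold with $\Ric\geq0$ and any two of its asymptotic cones have pointed Gromov--Hausdorff distance at most $\epsilon(n)$, then $\pi_1(M)$ is finitely generated.
\end{maincor}

Uniqueness may also be assumed on a cover.

\begin{mainthm}\label{B}
Let $M$ be an open manifold with $\Ric\geq0$. If some normal Riemannian cover of $M$ has a unique asymptotic cone, then $\pi_1(M)$ is finitely generated.
\end{mainthm}

For a universal cover with a unique asymptotic cone, this removes the metric cone assumption from Pan's theorem.

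We now turn to volume growth. Navarro--Pan--Zhu \cite[Question 1.4]{NPZ} asked whether $\mathrm{SV}(M)<2$ implies finite generation. For comparison, the balls in the example of \cite{BNS6} have volume at most $R^{3+\eta}$ along one sequence of radii and at least $R^{6-\eta}$ along another. Our last result shows that the exponent $2$ in that question cannot be raised. It also answers the second question of Problem \ref{problem} negatively.

\begin{mainthm}\label{C}
Let $\omega$ be a positive function with $\omega(R)\to\infty$ as $R\to\infty$. There is an open $4$-manifold $M$ with $\Ric>0$ and $\pi_1(M)\cong\Z[\frac12]/\Z$ such that:
\begin{enumerate}
\item $\V B_R(p)\leq R^2\omega(R)$ for all large $R$;
\item $\V B_{R}(p)\leq R\,\omega(R)$ along a sequence $R\to\infty$;
\item $\mathrm{IV}(M)=1$ and $\mathrm{SV}(M)=2$.
\end{enumerate}
\end{mainthm}

Products with spheres give examples with $\Ric\geq0$ and the same growth in every dimension $n\geq4$.

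\begin{rem}
The new content of Theorem \ref{C} is the volume estimate. The first $4$-manifold with $\Ric>0$ and this fundamental group is due to Wu--Yan \cite{WuYan}. Like theirs, our example alternates a $\Z_2$-equivariant cobordism with a change of holonomy. We also use Perelman's ambient space and neck \cite{Perelman}, and slowly varying cross-sections as in Colding--Naber \cite{CN13}. Those necks are nearly conical, so the area of a two-dimensional cross-section grows almost quadratically. The main new ingredient is a neck along which this area grows linearly (Proposition \ref{fast}). Examples with almost quadratic volume growth and infinite Betti numbers were given by Jiang \cite{Jiang}.
\end{rem}

Section 2 contains the proofs of Theorem \ref{A} and Corollary \ref{gap}. A sequence of long generators produces a branched cover $Y\to X$ of an asymptotic cone in which $x$ has at least two preimages. We lift the contractions of $X$ to the regular points of $Y$ and show that nearby regular points are carried to the same preimage of $x$. Since the regular set is connected, there is only one preimage. Section 3 proves Theorem \ref{B} by describing the isometry group of a self-similar cone and applying Pan's critical rescaling method. Section 4 constructs the example and is independent of the other two.

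\tableofcontents

\section{Self-similar asymptotic cones and finite generation}

Throughout the paper, a \emph{limit space} is a pointed Gromov--Hausdorff limit of complete $n$-manifolds with $\Ric\geq0$, where $n\geq2$. We use the following results of Colding--Naber.

\begin{thm}[{\cite[Theorems 1.18, 1.20, 1.21]{CN12}}]\label{CN}
Let $Y$ be a limit space that is not a point. For some $k\geq1$, the set $\mathcal R$ of points at which every tangent cone is $\R^k$ is dense and connected. The isometry group of $Y$ is a Lie group.
\end{thm}

We also need the Abresch--Gromoll inequality \cite{AG}. Suppose that $u$ is at distance $h$ from a minimal geodesic $zz'$ in a complete $n$-manifold with $\Ric\geq0$, and that $s=\min\{d(u,z),d(u,z')\}\geq2h$. Then
$$d(u,z)+d(u,z')-d(z,z')\leq8(h^n/s)^{1/(n-1)}.$$
Put $\epsilon_0=10^{-n}$ and pass to the limit. Any two points $z,z'$ at distance $2r>0$ in a limit space then have a midpoint $m$ such that
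\begin{equation}\label{excess}
d(u,z)+d(u,z')<(2+\epsilon_0)r\quad\text{whenever }d(u,m)\leq\epsilon_0r.
\end{equation}

A \emph{submetry} is a $1$-Lipschitz map $\pi:Y\to X$ such that, for all $z\in Y$ and $w\in X$, some $z'\in\pi^{-1}(w)$ satisfies $d(z,z')=d(\pi z,w)$. In particular, $d(\pi z,w)=d(z,\pi^{-1}(w))$. Theorem \ref{A} rests on the following result.

\begin{mainthm}\label{D}
Let $Y$ be a limit space and let $\pi:Y\to X$ be a submetry with discrete fibers. If $(X,x)$ is self-similar, then $\pi^{-1}(x)$ is a single point.
\end{mainthm}

We first bound the separation of each fiber by a quantity that depends only on the metric of $X$.

\begin{defn}
For $w\in X$, let $\rho(w)\in[0,\infty]$ be the supremum of all $R\geq0$ with the following property. For every $v$ with $0<r:=d(w,v)<R$, there is $v'$ such that
$$d(v,v')\leq\epsilon_0r,\qquad d(w,v')\geq(1+\epsilon_0/2)r.$$
\end{defn}

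If $\delta$ is a homothety of $X$ onto itself with ratio $\lambda$, then $\rho(\delta w)=\lambda\rho(w)$. Part (1) of the next lemma is a form of Sormani's halfway and uniform cut lemmas \cite{Sormani}.

\begin{lem}\label{separation}
Let $\pi:Y\to X$ be a submetry with discrete fibers, where $Y$ is a limit space that is not a point.
\begin{enumerate}
\item Distinct points of $\pi^{-1}(w)$ are at distance at least $2\rho(w)$.
\item If $z\in\mathcal R$, then $\rho(\pi z)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $z\in\pi^{-1}(w)$ and let $z'$ be a nearest other point of this fiber. Write $d(z,z')=2r$ and take the midpoint $m$ of (\ref{excess}). By the triangle inequality, no point of the fiber is closer to $m$ than $r$. Hence $d(\pi m,w)=r$.

Suppose that $r<\rho(w)$. Apply the definition to $v=\pi m$, and lift $v'$ to a point $u$ with $d(u,m)\leq\epsilon_0r$. Both $d(u,z)$ and $d(u,z')$ are at least $d(v',w)\geq(1+\epsilon_0/2)r$. This contradicts (\ref{excess}).

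(2) Put $w=\pi z$. Since $z$ is isolated in its fiber, $d(\pi u,w)=d(u,z)$ for all $u$ near $z$. Given $v$ with $d(v,w)=r$, lift it to $u$ with $d(u,z)=r$. Every tangent cone at $z$ is $\R^k$. So if $r$ is smaller than a constant depending only on $z$, there is $u'$ with $d(u,u')\leq\epsilon_0r$ and $d(z,u')\geq(1+\epsilon_0/2)r$. Take $v'=\pi u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $y,y'\in\pi^{-1}(x)$ are distinct. Choose $\tau>0$ so that each of them is at distance greater than $3\tau$ from all other points of this fiber.

Call $z,z'\in\mathcal R$ \emph{adjacent} if
$$d(z,z')<\tfrac12\max\{\rho(\pi z),\rho(\pi z')\}.$$
By Lemma \ref{separation}(2), the equivalence relation generated by adjacency has open classes in $\mathcal R$. Since $\mathcal R$ is connected and dense, there is a chain $z_0,\dots,z_l$ of successively adjacent points with $d(z_0,y)<\tau$ and $d(z_l,y')<\tau$. Set
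$$w_a=\pi z_a,\qquad\rho_a=\rho(w_a),\qquad\eta=\tfrac1{10}\min\{\tau,\rho_0,\dots,\rho_l\}.$$

Take homotheties $\delta_i$ of $X$ that fix $x$ and whose ratios increase strictly to $1$. Since $X$ is proper, a subsequence converges to an isometry $\kappa$. Then $\kappa^{-1}\delta_i$ converges to the identity. Thus there is a homothety $\delta$ fixing $x$, of ratio $\lambda\in(\frac34,1)$, such that $d(\delta w_a,w_a)<\eta$ for every $a$.

We lift the orbits of $\delta$ one step at a time. Put $z_a^0=z_a$, and choose $z_a^{j+1}\in\pi^{-1}(\delta^{j+1}w_a)$ with
$$d(z_a^j,z_a^{j+1})=d(\delta^jw_a,\delta^{j+1}w_a)<\lambda^j\eta.$$
We claim that whenever $|a-b|=1$,
\begin{equation}\label{contract}
d(z_a^j,z_b^j)\leq\lambda^jd(z_a,z_b)\quad\text{for all }j\geq0.
\end{equation}
By symmetry we may assume $\rho_a\geq\rho_b$, so that $D:=d(z_a,z_b)<\rho_a/2$. Suppose that (\ref{contract}) holds for $j$. There is a point $u\in\pi^{-1}(\delta^{j+1}w_a)$ with
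$$d(u,z_b^{j+1})=\lambda^{j+1}d(w_a,w_b)\leq\lambda^{j+1}D.$$
The triangle inequality gives
$$d(u,z_a^{j+1})\leq\lambda^j(2D+2\eta)<2\lambda^{j+1}\rho_a=2\rho(\delta^{j+1}w_a).$$
By Lemma \ref{separation}(1), $u=z_a^{j+1}$. This proves (\ref{contract}) for $j+1$.

Similarly, $d(z_0^j,y)\leq\lambda^j\tau$ for all $j$. Indeed, suppose this holds for $j$. Some $u\in\pi^{-1}(x)$ lies within $\lambda^{j+1}\tau$ of $z_0^{j+1}$. Then $d(u,y)\leq3\tau$, and so $u=y$.

Thus $z_0^j\to y$, and likewise $z_l^j\to y'$. But (\ref{contract}) gives $d(z_0^j,z_l^j)\to0$, a contradiction.
\end{proof}

We now apply Theorem \ref{D} to covering maps. Let $\Gamma$ be the deck group of a normal cover $(\widehat M,\hat p)\to(M,p)$. Put $|\gamma|=d(\gamma\hat p,\hat p)$, and let $\Gamma_r$ be the subgroup generated by $\{\gamma:|\gamma|<r\}$. We call $r$ a \emph{critical length} if some $\gamma\notin\Gamma_r$ has $|\gamma|=r$. These are the lengths of Gromov's short generators \cite{Gromov}.

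If $\Gamma$ is not finitely generated, it has arbitrarily large critical lengths. Indeed, each $\Gamma_R$ is finitely generated, and a shortest element of $\Gamma\setminus\Gamma_R$ has a critical length at least $R$.

\begin{prop}\label{critical}
Let $(M_i,p_i)$ be complete $n$-manifolds with $\Ric\geq0$ converging to $(X,x)$. If $1$ is a critical length of $\pi_1(M_i,p_i)$ for every $i$, then $(X,x)$ is not self-similar.
\end{prop}

\begin{proof}
Let $f_i:(N_i,q_i)\to(M_i,p_i)$ be the cover corresponding to the subgroup generated by loops of length less than $1$. It need not be normal. Every such loop at $p_i$ lifts to a loop at $q_i$. Hence $f_i$ maps $B_{1/2}(q_i)$ bijectively onto $B_{1/2}(p_i)$, and every other preimage of $p_i$ is at distance at least $1$ from $q_i$. Since $1$ is critical, some preimage is at distance exactly $1$.

Suppose that a point of $M_i$ has $m\geq1$ preimages in $B_R(q_i)$. That point lies in $B_R(p_i)$. By path lifting, every point of $B_{1/2}(p_i)$ has at least $m$ preimages in $B_{2R+1/2}(q_i)$. The Bishop--Gromov inequality gives
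\begin{equation}\label{multiplicity}
m\leq\frac{\V B_{2R+1/2}(q_i)}{\V B_{1/2}(q_i)}\leq(4R+1)^n.
\end{equation}

After passing to a subsequence, $(N_i,q_i)$ converges to a limit space $(Y,y)$, and $f_i$ converges to a submetry $\pi:Y\to X$. If $w_i\to w$, then every point of $\pi^{-1}(w)$ is a limit of points of $f_i^{-1}(w_i)$, because each $f_i$ is a submetry. By (\ref{multiplicity}), the fibers of $\pi$ are discrete. The fiber over $x$ contains two points at distance $1$. By Theorem \ref{D}, $(X,x)$ is not self-similar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\pi_1(M)$ is not finitely generated, take critical lengths $r_i\to\infty$. By Proposition \ref{critical}, a subsequential limit of $(r_i^{-1}M,p)$ is not self-similar.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Suppose that there are open $n$-manifolds $M_i$ with $\Ric\geq0$ and infinitely generated fundamental groups, such that any two asymptotic cones of $M_i$ are $1/i$-close. Choose a critical length $r_i$ so large that $(r^{-1}M_i,p_i)$ is $1/i$-close to an asymptotic cone of $M_i$ for all $r\geq r_i/i$. Pass to a limit $(r_i^{-1}M_i,p_i)\to(X,x)$.

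For fixed $\lambda>0$ and $i>\lambda$, the spaces $(\lambda r_i^{-1}M_i,p_i)$ and $(r_i^{-1}M_i,p_i)$ are $3/i$-close. Hence $(X,x)$ is self-similar, contrary to Proposition \ref{critical}.
\end{proof}

\section{Covering spaces with a unique asymptotic cone}

In this section we prove Theorem \ref{B}. Let $\widehat M\to M$ be a normal cover with deck group $\Gamma$ and unique asymptotic cone $(Y,y)$. Let $L$ be the isometry group of $Y$, and let $K$ be the compact stabilizer of $y$. Denote their Lie algebras by $\mathfrak l$ and $\mathfrak k$.

The first lemma replaces the description of the isometries of a metric cone used in \cite{Pan}. Decompositions of this kind are known in the theory of contraction groups \cite{HS}. We include a direct proof.

\begin{lem}\label{structure}
There is a one-parameter group of homotheties $\delta_\lambda$ of ratio $\lambda$ that fix $y$ and commute with $K$. Put $\alpha_\lambda(g)=\delta_\lambda g\delta_\lambda^{-1}$. Then $L=N\rtimes K$ for a closed, simply connected, nilpotent and $\alpha_\lambda$-invariant subgroup $N$. The projection $\pr:L\to K$ satisfies $\pr\circ\,\alpha_\lambda=\pr$, and $\alpha_\lambda\to\pr$ locally uniformly as $\lambda\to0$.
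\end{lem}

\begin{proof}
The homotheties of $Y$ form a locally compact group. It is an extension of $\R_+$ by the Lie group $L$, and hence is a Lie group. Since $(Y,y)$ is self-similar, the Lie algebra of the stabilizer of $y$ in this group contains a vector outside $\mathfrak k$. Averaging this vector over $K$ gives $\delta_\lambda$.

Write $d\alpha_\lambda=\lambda^D$, where $D$ is a derivation of $\mathfrak l$. It vanishes on $\mathfrak k$ and commutes with $\mathrm{Ad}(K)$. We have
\begin{equation}\label{displacement}
d(\alpha_\lambda(g)y,y)=\lambda\,d(gy,y).
\end{equation}

Let $\mu$ be an eigenvalue of $D$ with $\mathrm{Re}\,\mu\leq0$, and let $\xi\neq0$ be the real part of an eigenvector. There are $\lambda_j\to0$ such that $\lambda_j^D(t_j\xi)=\xi$, where $t_j=\lambda_j^{-\mathrm{Re}\,\mu}\leq1$. Applying (\ref{displacement}) to $\exp(st_j\xi)$ gives $\exp(s\xi)y=y$ for all $s$. Thus $\xi\in\mathfrak k$ and $\mu=0$. In particular, $\ker D=\mathfrak k$.

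Next suppose that $D\xi=\zeta\in\mathfrak k$. Averaging $\xi$ over the closure of $\exp(\R\zeta)$, we may assume $[\xi,\zeta]=0$. Then
$$\alpha_\lambda(\exp s\xi)y=\exp(s\xi)\exp\big(s(\log\lambda)\zeta\big)y=\exp(s\xi)y.$$
By (\ref{displacement}), $\xi\in\mathfrak k$, and so $\zeta=0$.

Therefore $\mathfrak l=\mathfrak n\oplus\mathfrak k$, where $\mathfrak n$ corresponds to the eigenvalues with positive real part. Since $D$ is a derivation, $\mathfrak n$ is a nilpotent subalgebra. It is normalized by $K$.

The map $\mathfrak n\times K\to L$, $(\xi,k)\mapsto\exp(\xi)k$, is a diffeomorphism from a neighborhood of $\{0\}\times K$ onto a neighborhood of $K$. It intertwines $\lambda^D\times\mathrm{id}$ with $\alpha_\lambda$. As $\lambda\to0$, these two actions carry every compact set into the respective neighborhoods; for $\alpha_\lambda$ this follows from (\ref{displacement}). So the map is a global diffeomorphism, and $N=\exp\mathfrak n$ has the stated properties.
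\end{proof}

Let $\Omega$ be the set of limit points, as $r\to\infty$, of the continuous curve
$$c(r)=(r^{-1}\widehat M,\hat p,\Gamma)$$
in the equivariant Gromov--Hausdorff topology \cite{FY}. It is compact and invariant under rescaling.

Each element of $\Omega$ has the form $(Y,y,G)$, where $G\leq L$ is a closed subgroup determined up to conjugation by $K$. We denote it simply by $G$. Rescaling by $\lambda$ replaces $G$ with $\alpha_\lambda(G)$. Up to subsequences and conjugation by $K$, convergence in $\Omega$ is local Hausdorff convergence of closed subgroups of $L$. A \emph{blow-up} of $G$ is a limit of $\alpha_{\lambda_j}(G)$ with $\lambda_j\to\infty$, and a \emph{blow-down} is such a limit with $\lambda_j\to0$.

The next lemma is a version of Pan's critical rescaling argument \cite{Pan}. See also \cite[Section 2.2]{Huang26}.

\begin{lem}\label{rescaling}
Let $a\leq b$ be bounded, integer-valued, scale-invariant functions on $\Omega$. Suppose that:
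\begin{enumerate}
\item $a$ is upper semicontinuous and $b$ is lower semicontinuous;
\item $b(G')\leq a(G)$ for every blow-up $G'$ of $G$;
\item $a(G')\geq b(G)$ for every blow-down $G'$ of $G$.
\end{enumerate}
Then $a=b$ on $\Omega$.
\end{lem}

\begin{proof}
Let $m=\max b$. The set $\mathcal A=\{a=m\}$ is compact and scale-invariant, and it is nonempty by (3). It is contained in the open set $\mathcal U=\{b=m\}$.

Suppose that $\mathcal A\neq\Omega$. Choose $\epsilon>0$ so that the closed $\epsilon$-neighborhood of $\mathcal A$ in $\Omega$ lies in $\mathcal U$ and is not all of $\Omega$. Take $r_j\to\infty$ with $d(c(r_j),\mathcal A)\to0$. Let $R_j>r_j$ be the first value with $d(c(R_j),\mathcal A)=\epsilon$. Since $\mathcal A$ is scale-invariant, $R_j/r_j\to\infty$.

Let $G$ be a subsequential limit of $c(R_j)$. Then $G\notin\mathcal A$. For every $\lambda\geq1$, the cone $\alpha_\lambda(G)=\lim c(R_j/\lambda)$ is within $\epsilon$ of $\mathcal A$. So the blow-ups of $G$ lie in $\mathcal U$, and (2) gives $a(G)=m$. This is a contradiction.
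\end{proof}

\begin{prop}\label{connected}
The orbit $Gy$ is connected for every $G\in\Omega$.
\end{prop}

\begin{proof}
\emph{Step 1: $\pr G=G\cap K$.} Fix a finite-dimensional representation $V$ of $K$. Let $a(G)$ and $b(G)$ be the codimensions of the fixed spaces $V^{G\cap K}$ and $V^{\pr G}$. We check the conditions of Lemma \ref{rescaling}.

Let $G_j\to G$. The groups $G_j\cap K$ eventually lie in any given neighborhood of $G\cap K$. So averaging over $G_j\cap K$ is injective on $V^{G\cap K}$ for large $j$, and $a(G_j)\leq a(G)$. Any limit of the subspaces $V^{\pr G_j}$ is fixed by $\pr G$, so $b(G)\leq\liminf b(G_j)$. This proves (1).

Let $g=\lim\alpha_{\lambda_j}(g_j)$ with $g_j\in G$ and $\lambda_j\to\infty$. By (\ref{displacement}), a subsequence of $g_j$ converges to some $k\in G\cap K$. Then $\pr g=\lim\pr g_j=k$, which proves (2). Every blow-down of $G$ contains $\pr G$, which proves (3).

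Thus $V^{G\cap K}=V^{\pr G}$ for every $V$. A closed subgroup of a compact Lie group is the stabilizer of a vector in some representation. Hence $\pr G=G\cap K$.

\emph{Step 2: $T=G\cap N$ is connected.} Let $\widehat T$ be the smallest closed connected subgroup of $N$ containing $T$. Its Lie algebra is generated by $\log T$, and $\widehat T/T$ is compact \cite[Theorem 2.1]{Rag}. Now put $a(G)=\dim T$ and $b(G)=\dim\widehat T$.

Suppose that $G_j\to G$ and that $g_j\in G_j$ converges to $g\in T$. By Step 1, $g_j(\pr g_j)^{-1}$ lies in $T_j=G_j\cap N$, and it also converges to $g$. So $T_j\to T$. Any limit of the Lie algebras of $T_j$ lies in the Lie algebra of $T$. Any limit of the Lie algebras of $\widehat T_j$ is a subalgebra containing $\log T$. This proves (1).

If $\alpha_{\lambda_j}(g_j)$ converges, with $g_j\in T$ and $\lambda_j\to\infty$, then $g_j\to e$. So $\log g_j\in\mathrm{Lie}(T)$ for large $j$. For a blow-up $G'$, the set $\log(G'\cap N)$ therefore lies in a limit of the subalgebras $d\alpha_{\lambda_j}(\mathrm{Lie}(T))$. This proves (2).

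Finally, write $\widehat T=CT$ with $C\subset N$ compact. As $\lambda\to0$, the set $\alpha_\lambda(C)$ shrinks to $e$. So a blow-down of $G$ contains a limit of the groups $\alpha_{\lambda_j}(\widehat T)$, which proves (3).

Lemma \ref{rescaling} gives $T=\widehat T$. By Step 1, $Gy=Ty$, and this set is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, $\pi_1(\widehat M)$ is finitely generated. It remains to prove the same for $\Gamma$.

Otherwise, take critical lengths $r_i\to\infty$ of $\Gamma$. The distance between $\Gamma_{r_i}\hat p$ and its complement in $\Gamma\hat p$ is exactly $r_i$. In a subsequential limit $(Y,y,G)$ of $c(r_i)$, the orbit $Gy$ is thus the union of two nonempty closed sets at distance $1$. This contradicts Proposition \ref{connected}.
\end{proof}

\section{Infinite generation with almost quadratic volume growth}

In this section we prove Theorem \ref{C}.

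\subsection{Blocks}

A \emph{block} is a compact connected Riemannian manifold $Q$ with $\Ric>0$ whose boundary is divided into two nonempty parts $\partial_-Q$ and $\partial_+Q$. The second fundamental form $\II$ is taken with respect to the unit normal $\nu$ that points inward on $\partial_-Q$ and outward on $\partial_+Q$. For a metric $dr^2+g_r$, it equals $\frac12\partial_rg_r$ at both ends.

\begin{lem}[Perelman \cite{Perelman}; see also \cite{BWW}]\label{glue}
Glue two compact manifolds $Q,Q'$ with $\Ric>0$ by an isometry $\partial_+Q\to\partial_-Q'$. If $\II_Q>\II_{Q'}$ along the seam, then the metric can be smoothed with $\Ric>0$. The change can be made arbitrarily small in $C^0$ and supported arbitrarily close to the seam.
\end{lem}

For $dr^2+g_r$, put $S=\frac12g_r^{-1}\partial_rg_r$ and $H=\operatorname{tr}S$. The Gauss--Codazzi and Riccati equations give
\begin{equation}\label{ricci}
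\begin{gathered}
\Ric(\partial_r,\partial_r)=-\partial_rH-|S|^2,\qquad\Ric(\partial_r,\cdot)|_{\text{slice}}=\dv S-dH,\\
\Ric|_{\text{slice}}=\Ric_{g_r}-\partial_rS-HS,
\end{gathered}
\end{equation}
where the last identity is between endomorphisms.

If $\iota$ is an isometry of $Q$, let $Q_\iota(\ell)$ be the quotient of $Q\times\R$ by $(q,\theta)\mapsto(\iota q,\theta+\ell)$. The next lemma turns three-dimensional blocks into four-dimensional ones.

\begin{lem}\label{circle}
Let $Q$ be a block, let $\iota$ be an isometry preserving $\partial_\pm Q$, and let $\kappa>0$. There is an $\iota$-invariant function $1\leq h\leq2$ such that $g_Q+h^2d\theta^2$ has $\Ric>0$ on $Q_\iota(\ell)$ for every $\ell$. On $\partial_-Q$ we have $h=1$ and $\partial_\nu h<\kappa$. On $\partial_+Q$, the function $h$ is constant and $\partial_\nu h>0$.
\end{lem}

\begin{proof}
Let $\Delta u=-\epsilon$, with $u=0$ on $\partial_-Q$ and $u=1$ on $\partial_+Q$. By uniqueness, $u$ is $\iota$-invariant. The Hopf lemma gives $\partial_\nu u>0$ on $\partial_+Q$ when $\epsilon=0$, and hence for some $\epsilon>0$. Put $h=1+\delta u$. The Ricci tensor is
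$$(\Ric_Q-h^{-1}\mathrm{Hess}\,h)\oplus(-h^{-1}\Delta h),$$
so any small $\delta>0$ works.
\end{proof}

The second fundamental form of the new block is $\II_Q\oplus h^{-1}\partial_\nu h$. In the circle direction it is positive on $\partial_+$ and as small as we wish on $\partial_-$. So this direction never obstructs the next gluing.

The next block removes the holonomy of a mapping torus.

\begin{lem}\label{untwist}
Let $\Sigma$ be a round $2$-sphere of radius $\rho$, let $\iota$ be a rotation by $\pi$, and let $\ell\geq\ell_0>0$. For every $\kappa>0$ there is a block $dr^2+g_r$ from $\Sigma_\iota(\ell)$ to a Riemannian product of a round sphere and a circle, with $\II<\kappa$ on $\partial_-$ and $\II>0$ on $\partial_+$. Its slices have volume at most $C(\rho,\ell_0)\,\ell$.
\end{lem}

\begin{proof}
Let $X$ be the $2\pi$-periodic Killing field whose time-$\pi$ flow is $\iota$. Fix a smooth function $\chi$ equal to $\frac12$ on $(0,1]$ and to $0$ on $[2,\infty)$. For $0<c\leq1\leq T$ and $t=1+cr\in[1,3T]$, put
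$$a=\chi(t/T),\qquad h=\frac{\ell}{2\pi}\sqrt t.$$
On $\Sigma\times\R/2\pi\Z$, let $g_r$ give the vector $V+\xi\partial_\theta$ the squared length $|V+a\xi X|^2+h^2\xi^2$. This is the mapping torus of a rotation by $2\pi a$. So the first slice is $\Sigma_\iota(\ell)$ and the last is a product.

On each slice, $E=(\partial_\theta-aX)/h$ is a parallel unit field. With $\tau=a'/(2h)$,
$$S=\frac{h'}hE\otimes E+\tau(X\otimes E+E\otimes X),\qquad\partial_rE=-\frac{h'}hE-2\tau X.$$
In particular $\dv S=0$. For $V\in T\Sigma$, (\ref{ricci}) gives
\begin{gather*}
\Ric(\partial_r,\partial_r)=\Ric(E,E)=-h''/h-2\tau^2|X|^2,\\
\Ric(E,V)=-\tau'\langle X,V\rangle,\qquad\Ric(V,V)=\rho^{-2}|V|^2+2\tau^2\langle X,V\rangle^2.
\end{gather*}
The other components vanish. Here $-h''/h=c^2/(4t^2)$, while $|\tau|\leq CcT^{-3/2}$ and $|\tau'|\leq Cc^2T^{-5/2}$. So $\Ric>0$ for some $T=T(\rho,\ell_0)$ independent of $c$.

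At both ends, the principal curvatures are $0,0,c/(2t)$. Take $c<\kappa$. Finally, replace $\rho$ by $\rho(1+\epsilon r)$ with $\epsilon>0$ very small. This preserves $\Ric>0$ and makes $\II>0$ on $\partial_+$.
\end{proof}

\subsection{Necks over rotationally symmetric spheres}

Use the height $z\in[-1,1]$ and the angle $\psi$ as coordinates on $S^2$, and put $\zeta=1-z^2$. A \emph{profile} is a smooth function $\Phi$ on $[0,1]$, positive on $(0,1]$, with $\Phi(0)=0$ and $\Phi'(0)=1$. It defines a smooth metric
$$g_\Phi=\frac{dz^2}{\Phi(\zeta)}+\Phi(\zeta)\,d\psi^2.$$
Every rotationally symmetric sphere with an equatorial reflection has the form $Ag_\Phi$ for a constant $A>0$. Its area is $4\pi A$, and it is round when $\Phi(\zeta)=\zeta$. From now on, $\iota(z,\psi)=(-z,-\psi)$. This is an isometry of every $g_\Phi$, and it is a rotation by $\pi$ of the round sphere.

For a family of profiles with derivative $\dot\Phi$, put $B=\frac12g_\Phi^{-1}\dot g_\Phi$. Write $K$ for the Gauss curvature. In the metric $Ag_\Phi$, a direct computation gives
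\begin{equation}\label{profile}
K=\frac{\Phi'-2z^2\Phi''}{A},\qquad B=\frac{\dot\Phi}{2\Phi}\operatorname{diag}(-1,1),\qquad|\dv B|^2=\frac{z^2(\dot\Phi')^2}{A\Phi}.
\end{equation}

Our first neck is a quantitative version of those in \cite{Perelman,CN13}.

\begin{lem}\label{slow}
Let $\Phi_s=(1-s)\Phi_0+s\Phi_1$ and $g_s=Ag_{\Phi_s}$ for $s\in[0,1]$. Suppose that, for some $\lambda,\Lambda>0$,
$$K_s\geq\lambda^2,\qquad|\Phi_1-\Phi_0|\leq\Lambda\Phi_s,\qquad|\dv B_s|^2\leq\Lambda K_s.$$
Then there are $F=F(\Lambda)$ and an $\iota$-invariant block $dr^2+f(r)^2g_{s(r)}$ from $g_0$ to $F^2g_1$. It has $1\leq f\leq F$ and length at most $2F/\lambda$. Moreover, $\II<\lambda$ on $\partial_-$ and $\II>0.9\lambda/F$ on $\partial_+$.
\end{lem}

\begin{proof}
Put $F=e^N$. Solve $f'=0.95\lambda f^{-1/(20N)}$ with $f(0)=1$, and stop when $f=F$. Then $0.9\lambda<f'\leq0.95\lambda$. Set $s=\chi(N^{-1}\log f)$, where $\chi:[0,1]\to[0,1]$ is a fixed smooth function equal to $0$ near $0$ and to $1$ near $1$. All assertions other than $\Ric>0$ follow at once.

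Let $q=f'/f$, and let $\bar K=K_s/f^2$ be the curvature of the slice. Then $q^2\leq0.91\bar K$, $S=qI+s'B$, $H=2q$, and $f''/f=-q^2/(20N)$. Also $|s'|\leq Cq/N$ and $|s''|\leq Cq^2/N$, while $|B|+|\partial_sB|\leq C$, where $C=C(\Lambda)$. By (\ref{ricci}), for a unit vector $V$ tangent to the slice,
\begin{gather*}
\Ric(\partial_r,\partial_r)\geq q^2\Big(\frac1{10N}-\frac C{N^2}\Big),\qquad\Ric(\partial_r,V)^2\leq\frac{Cq^2}{N^2}\bar K,\\
\Ric(V,V)\geq\Big(0.09-\frac CN\Big)\bar K.
\end{gather*}
Hence $\Ric>0$ when $N=N(\Lambda)$ is large.
\end{proof}

The next neck stretches the sphere at a linear rate while its width stays bounded. For $\mu\geq1$ and $0\leq\eta\leq\frac12$, define
$$G(s)=2(1-\eta)\big(1-(1+s)^{-1/2}\big)+\eta s,\qquad\Phi_{\mu,\eta}(\zeta)=\mu^{-1}G(\mu\zeta).$$
These profiles are strictly concave, and
$$\Phi_{\mu,\eta}'=(1-\eta)(1+\mu\zeta)^{-3/2}+\eta.$$
By (\ref{profile}), the curvature of $Ag_{\Phi_{\mu,\eta}}$ exceeds $\eta/A$ and decreases strictly from the poles to the equator.

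\begin{prop}\label{fast}
There is a universal constant $C_0\geq1$ with the following property. Let $r_0\geq C_0\sqrt{A_0}$, $t_*\geq2$ and $\eta=1/t_*$. Then there is a block
$$dr^2+A_0t\,g_{\Phi_{\mu(t),\eta}},\qquad t=r/r_0\in[1,2t_*],$$
with $\mu(1)=1$ and $t_*\leq\mu(2t_*)\leq2t_*$. It has $\II\leq1/r_0$ on $\partial_-$ and $\II=1/(4t_*r_0)$ on $\partial_+$.
\end{prop}

\begin{proof}
Put $v=sG'/G\in(0,1]$ and $m=-s^2G''/G\geq0$. We first show that
\begin{equation}\label{key}
m\leq\tfrac45\,v(2-v).
\end{equation}
When $\eta=0$, write $x=(1+s)^{-1/2}$. Then $v=x(1+x)/2$ and $m=\frac32(1-x^2)v$. So (\ref{key}) reduces to $11x^2-4x+1\geq0$, which is true. For a linear function, $(v,m)=(1,0)$. For general $\eta$, the pair $(v,m)$ is a convex combination of these two pairs. Since $v(2-v)$ is concave, (\ref{key}) follows.

As $s\,\partial_sv=v-v^2-m$, we also obtain $|s\,\partial_sv|\leq2v$.

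Fix a smooth function $\beta$ with values in $[0,1]$, equal to $1$ on $(0,1]$ and to $0$ on $[\frac32,\infty)$. Define $\mu$ by
$$\mu(1)=1,\qquad t\,\partial_t\log\mu=b:=\beta(t/t_*).$$
Then $\mu\leq t$, with equality for $t\leq t_*$. We evaluate $G$, $v$ and $m$ at $s=\mu\zeta$, and we write $A=A_0t$. Differentiation gives
$$r\,\partial_r\log\Phi=-b(1-v),\qquad r\,\partial_r\Phi'=b\,sG''.$$
So the principal curvatures of the slices are
$$k_\pm=\frac{1\pm b(1-v)}{2r},\qquad H=\frac1r.$$
This proves the assertions about $\II$.

By (\ref{ricci}),
$$\Ric(\partial_r,\partial_r)=\frac{1-b^2(1-v)^2}{2r^2}\geq\frac{v(2-v)}{2r^2}>0.$$
Let $V$ be a unit vector tangent to the slice. Since $K\geq2z^2|\Phi''|/A$, equations (\ref{profile}) and (\ref{key}) give
\begin{equation}\label{mixed}
\Ric(\partial_r,V)^2\leq K\frac{(\partial_r\Phi')^2}{2\Phi|\Phi''|}=K\frac{b^2m}{2r^2}\leq\frac45K\,\Ric(\partial_r,\partial_r).
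\end{equation}

It remains to estimate the tangential terms. For a universal constant $C$,
$$|\partial_rk_\pm+Hk_\pm|=\frac{|r\partial_r(b(1-v))|}{2r^2}\leq\frac{v+C\mathbf 1_{\{t\geq t_*\}}}{r^2}.$$
We have $G'\leq AK$ and $G(s)\geq s/(1+s)$. Therefore
$$v\leq(1+s)G'\leq2A_0t^2K.$$
For $t\geq t_*$, we also have $1\leq t\eta\leq tG'\leq A_0t^2K$. So the preceding error is at most $(2+C)A_0K/r_0^2$, which is at most $K/10$ when $C_0$ is large. Thus $\Ric(V,V)\geq\frac9{10}K$. Together with (\ref{mixed}), this proves $\Ric>0$.
\end{proof}

\subsection{The doubling block}

The following version of Perelman's ambient space is adapted to a prescribed boundary.

\begin{lem}\label{ambient}
Let $\Sigma=(S^2,Ag_\Phi)$ have meridians of length $L$. Suppose that its curvature is positive and decreases strictly from the poles to the equator. Then there is a block $P$, diffeomorphic to a $3$-ball with two balls removed, with an isometric involution such that:
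\begin{enumerate}
\item $\partial_-P$ consists of two copies of $\Sigma$ exchanged by the involution, and $\II\leq\sqrt3\pi/(2L)$ there;
\item $\partial_+P=(S^2,A'g_\Psi)$ has positive curvature and $\II>0$, and the involution acts on it as $\iota$;
\item $\V P\leq CL\area\Sigma$ and $\area\partial_+P\leq C\area\Sigma$, where $C$ is universal.
\end{enumerate}
\end{lem}

\begin{proof}
The statement is scale-invariant. Normalize $L=\pi$ and write the metric as $ds^2+w(s)^2d\psi^2$. By symmetry, $w(s)=W_0(\sin s)$ for a smooth function $W_0$ on $[0,1]$. It extends to a smooth odd function, $W_0'(0)=1$, and $W_0'>0$ because $K>0$.

We claim that $W_0''\leq0$ and $W_0''(1)<0$. With $u=(w'/w)\tan s$, we have
$$K=u-\cos^2s\,\frac{W_0''}{W_0}.$$
Fix $s\in(0,\pi/2)$, and put $k=K(s)$ and $x=\pi/2-s$. If $k\geq1$, Riccati comparison from the pole gives $w'/w\leq\cot s$. Hence $u\leq1\leq k$. If $k<1$, comparison from the equator gives
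$$u\leq\sqrt k\tan(\sqrt k\,x)\cot x\leq k.$$
So $W_0''\leq0$. The middle expression equals $k-k(1-k)x^2/3+O(x^4)$. Since $K$ is not constant and $L=\pi$, Sturm comparison gives $K(\pi/2)<1$. Letting $x\to0$ yields $W_0''(1)<0$.

We can therefore extend $W(y)=\frac12W_0(2y)$ smoothly from $[0,\frac12]$ to $[0,1]$, keeping $W'>0$ and $W''\leq0$. Let $D=\{(x_0,x_1,y)\in S^2:y\geq0\}$ be the unit hemisphere. Then
$$g_D+W(y)^2d\psi^2$$
is a smooth metric on $S^3$. It has positive sectional curvature, because
$$-\mathrm{Hess}_DW=yW'g_D-W''dy^2.$$
For $\delta<\pi/2$, the sphere of radius $\delta$ about a point of $\partial D$ has the metric
$$\sin^2\delta\,ds^2+W(\sin\delta\sin s)^2d\psi^2.$$
Its principal curvatures are $\cot\delta$ and $(yW'/W)\cot\delta$. Both lie in $(0,\cot\delta]$. For $\delta=\pi/6$, this sphere is $\Sigma$ with lengths halved.

Take the closed ball of radius $2\pi/5$ about $(1,0,0)$. Remove the two open balls of radius $\pi/6$ about $(\cos\frac\pi5,\pm\sin\frac\pi5,0)$; their closures are disjoint and lie in its interior. Double all lengths, and call the result $P$. The involution $(x_1,\psi)\mapsto(-x_1,-\psi)$ satisfies (1) and (2), where the positive curvature of $\partial_+P$ follows from the Gauss equation.

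By concavity, $W\leq W_0(1)$ and $\area\Sigma\geq4\pi W_0(1)$. This gives (3).
\end{proof}

We denote the involution of $P$ by $\iota$ as well. Next we connect the neck of Proposition \ref{fast} to such a block, with constants that do not depend on the length of the neck.

\begin{prop}\label{join}
Let $Q_1$ be the block of Proposition \ref{fast}. There are blocks $Q_2\cong[0,1]\times S^2$ and $P$, the latter as in Lemma \ref{ambient}, with the following properties. The hypotheses of Lemma \ref{glue} hold between $\partial_+Q_1$ and $\partial_-Q_2$, and between $\partial_+Q_2$ and each component of $\partial_-P$. Moreover,
$$\V Q_2+\V P\leq Ct_*^2,\qquad\area\partial_+P\leq Ct_*,$$
where $C=C(A_0,r_0)$ is independent of $t_*$.
\end{prop}

\begin{proof}
The boundary $\partial_+Q_1$ has the metric $Ag_{\Phi_0}$ and $\II=\lambda$, where
$$A=2A_0t_*,\qquad\lambda=\frac1{4t_*r_0},\qquad\Phi_0=\Phi_{\mu,\eta},\qquad1\leq\mu\eta\leq2.$$
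Put $\eta_1=A\lambda^2=b_0\eta$, where $b_0=A_0/(8r_0^2)\leq1$. Let $\Phi_1=\Phi_{J\mu,\eta_1}$, with $J\geq1$ to be chosen. Then
$$\eta_1\zeta\leq\Phi_1\leq\eta_1\Big(\zeta+\frac2{Jb_0}\Big).$$
The meridians of $Ag_{\Phi_1}$ have length $L=\sqrt A\int_{-1}^1\Phi_1^{-1/2}\,dz$. So we can fix $J=J(b_0)$ such that
\begin{equation}\label{length}
0.97\pi\leq\lambda L\leq\pi.
\end{equation}

We check the hypotheses of Lemma \ref{slow}. First, $K_s\geq\eta_1/A=\lambda^2$. In what follows, the implied constants depend only on $b_0$. Put $\Pi=(1+\mu\zeta)^{-3/2}$ and $\sigma=\min\{1,\mu\zeta\}$. For $s=0,1$, and hence for all $s\in[0,1]$,
$$\Phi_s'\asymp\Pi+\eta,\qquad-\Phi_s''\asymp\mu(1+\mu\zeta)^{-5/2},\qquad\Phi_s\gtrsim\sigma/\mu.$$
In particular $\Phi_0\asymp\Phi_1$, so $|\Phi_1-\Phi_0|\lesssim\Phi_s$. Since $\Phi_0'(0)=\Phi_1'(0)$, we also have $|\Phi_1'-\Phi_0'|\lesssim\sigma(\Pi+\eta)$. Using $\eta\leq2/\mu$, we obtain
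$$A\Phi_sK_s\gtrsim\sigma\Big(\frac\eta\mu+z^2(1+\mu\zeta)^{-5/2}\Big)\gtrsim\sigma(\eta^2+z^2\Pi^2)\gtrsim z^2(\Phi_1'-\Phi_0')^2.$$
By (\ref{profile}), $|\dv B_s|^2\lesssim K_s$.

Lemma \ref{slow} now gives $Q_2$, with $F$ independent of $t_*$. Apply Lemma \ref{ambient} to $\Sigma=\partial_+Q_2$, whose meridians have length $FL$. By (\ref{length}),
$$\II_{Q_2}>\frac{0.9\lambda}F\geq\frac{0.873\pi}{FL}>\frac{\sqrt3\pi}{2FL}\geq\II_P.$$
Finally, $A$, $1/\lambda$ and $L$ are all at most $Ct_*$. The volume and area bounds follow.
\end{proof}

\subsection{Construction of the example}

\begin{proof}[Proof of Theorem \ref{C}]
After decreasing $\omega$, we may assume that it is nondecreasing and that $\omega(R)\leq\log R$ for large $R$.

We construct compact manifolds $M_0\subset M_1\subset\cdots$ by attaching blocks, and we smooth the seams at the end. Each $\partial M_i$ will have $\II>0$. For $i\geq1$, it will be a mapping torus $\Sigma_\iota(\ell)$ of a positively curved sphere $\Sigma=(S^2,Ag_\Psi)$.

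Let $M_0=D^2\times S^2$ with the metric
$$dr^2+\sin^2r\,d\theta^2+(1-\epsilon\cos r)^2g_{S^2},\qquad0\leq r\leq1.$$
For small $\epsilon>0$, it has $\Ric>0$ and $\II>0$.

\emph{The inductive step.} To obtain $M_{i+1}$, we attach the following blocks to $M_i$ in order. Each three-dimensional block is first made four-dimensional by Lemma \ref{circle}.

\begin{enumerate}
\item The cylinder $dr^2+(1+cr)^{1/2}g_{\partial M_i}$, $0\leq r\leq1/c$. Since $\partial M_i$ has $\Ric\geq0$, (\ref{ricci}) shows that the cylinder has $\Ric>0$. Its slices have $\II=c/(4+4cr)$, and its last slice does not depend on $c$.
\item The block of Lemma \ref{slow} from the profile $\Psi$ to the round profile, with monodromy $\iota$.
\item The block of Lemma \ref{untwist}. The boundary is now a product.
\item The block of Lemma \ref{slow} from the round profile to $\Phi_{1,\eta}$.
\item The block $Q_1$ of Proposition \ref{fast}.
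\item The block $Q_2$ of Proposition \ref{join}.
\item The block $P_\iota(\ell/2)$, where $P$ is given by Proposition \ref{join} and $\ell$ is the length of the circle at the end of (6). Since $\iota$ exchanges the two components of $\partial_-P$, the inner boundary of this block is the product of $\partial_+Q_2$ with a circle of length $\ell$.
\end{enumerate}
For $i=0$, we omit (2) and (3).

In (2) and (4), the hypotheses of Lemma \ref{slow} hold for all small $\lambda$, with $\Lambda$ independent of $\lambda$ and of the scale. In (4), they hold uniformly for $\eta\in[0,\frac12]$, by compactness. In each of (1)--(4), the form $\II$ on $\partial_-$ can be made as small as Lemma \ref{glue} requires. None of these choices affects the volume bounds in Lemmas \ref{circle}, \ref{untwist} and \ref{slow}. So all slices in (1)--(4) have volume at most a constant $E\geq1$ that depends only on $\partial M_i$.

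We choose the parameters in the following order. First we choose $c$, then the blocks (2) and (3), and then the parameter $\lambda$ of (4). The sphere at the end of (4) is $A_0g_{\Phi_{1,\eta}}$, and both $A_0$ and the lower bound for its $\II$ are independent of $\eta$. So we can next choose $r_0\geq2E$ large enough to attach (5). Then we choose $t_*=1/\eta$, and finally the functions of Lemma \ref{circle} on (4)--(7). We remain free to take $1/c$ and $t_*$ as large as we wish.

\emph{The fundamental group.} The blocks (1)--(6) are collars. Since $P$ is simply connected, the fundamental group of (7) is infinite cyclic, with a generator $\gamma$. The generator of the inner boundary maps to $\gamma^2$, and that of the outer boundary maps to $\gamma$.

By van Kampen's theorem and induction, $\pi_1(M_i)\cong\Z/2^i\Z$ is generated by the boundary, and $\pi_1(M_i)\to\pi_1(M_{i+1})$ is injective. So $M=\bigcup M_i$ has fundamental group $\Z[\frac12]/\Z$.

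\emph{The volume.} Define a continuous function $\varrho$ on $M$ as follows. It is zero on $M_0$. It equals $r$ plus a constant on each of (1)--(5), and it is constant on (6) and (7). Before smoothing, $\varrho$ is $1$-Lipschitz. Put
$$R_i=\varrho(\partial M_i),\qquad R_i'=R_i+1/c,\qquad\mathcal V(R)=\V\{\varrho<R\}.$$
We will arrange that, for $i\geq1$,
\begin{equation}\label{induction}
\V M_i\leq R_i^2\omega(R_i),\qquad\V\partial M_i\leq R_i\omega(R_i).
\end{equation}

The slices of (1) have volume at most $2\V\partial M_i$. So (\ref{induction}) gives
$$\mathcal V(R)\leq3R^2\omega(R)\quad\text{for }R_i\leq R\leq R_i',\ i\geq1.$$
Choose $c\leq1$ so small that $\V M_i+2E\leq\omega(R)\leq R$ for all $R\geq R_i'$. Then
$$\mathcal V(R_i')\leq\V M_i+ER_i'\leq R_i'\omega(R_i').$$
The slices of (5) have volume at most $2Er/r_0\leq2E+\varrho$. Hence
$$\mathcal V(R)\leq\V M_i+2ER+R^2\leq2R^2\quad\text{for }R_i'\leq R\leq R_{i+1}.$$
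Since $R_{i+1}\geq t_*$, Proposition \ref{join} gives
$$\V M_{i+1}\leq CR_{i+1}^2,\qquad\V\partial M_{i+1}\leq CR_{i+1},$$
with $C$ independent of $t_*$. Choosing $t_*$ with $\omega(t_*)\geq C$ proves (\ref{induction}) for $i+1$.

Now smooth all seams by Lemma \ref{glue}, changing lengths and volumes by a factor of at most $2$. The resulting metric has $\Ric>0$. It is complete, because $\varrho$ is proper and Lipschitz. For $p\in M_0$, we have $\V B_R(p)\leq2\mathcal V(2R)$. Thus $\V B_R(p)\leq24R^2\omega(2R)$ for all large $R$, and $\V B_R(p)\leq4R\,\omega(2R)$ for $R=R_i'/2$. Running the construction with $\omega(R/2)/24$ in place of $\omega(R)$ gives assertions (1) and (2) of the theorem.

Since $\omega\leq\log$, we get $\mathrm{SV}(M)\leq2$ and $\mathrm{IV}(M)\leq1$. The Calabi--Yau bound \cite{Yau} gives $\mathrm{IV}(M)\geq1$. Finally, block (5) has volume at least $t_*^2/C'$ and lies in $B_{C't_*}(p)$, with $C'$ independent of $t_*$. By taking $t_*$ large, we also ensure that $\V B_R(p)\geq R^{2-1/(i+1)}$ at $R=C't_*$. Hence $\mathrm{SV}(M)=2$.
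\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} U. Abresch and D. Gromoll, \emph{On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc. 3 (1990).

\bibitem{BWW} B. Botvinnik, M. Walsh and D. Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. 23 (2019).

\bibitem{BNS7} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).

\bibitem{BNS6} E. Bru\`e, A. Naber and D. Semola, \emph{Six-dimensional counterexample to the Milnor conjecture}, J. Eur. Math. Soc.; arXiv:2311.12155.

\bibitem{CN12} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem{CN13} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013).

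\bibitem{FY} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

\bibitem{Gromov} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem{HS} W. Hazod and E. Siebert, \emph{Continuous automorphism groups on a locally compact group contracting modulo a compact subgroup and applications to stable convolution semigroups}, Semigroup Forum 33 (1986).

\bibitem{Huang24} H. Huang, \emph{Finite generation of fundamental groups for manifolds with nonnegative Ricci curvature whose universal cover is almost $k$-polar at infinity}, J. Reine Angew. Math. (2025).

\bibitem{Huang26} H. Huang, \emph{Fundamental groups in the five dimensional Pan--Rong conjecture}, arXiv:2609.09080.

\bibitem{Jiang} H. Jiang, \emph{Examples of open manifolds with almost quadratic volume growth and infinite Betti numbers}, arXiv:2505.20599.

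\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{Milnor} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).

\bibitem{NPZ} D. Navarro, J. Pan and X. Zhu, \emph{On the topology of manifolds with nonnegative Ricci curvature and linear volume growth}, arXiv:2410.15488.

\bibitem{Pan} J. Pan, \emph{Nonnegative Ricci curvature, stability at infinity and finite generation of fundamental groups}, Geom. Topol. 23 (2019).

\bibitem{PanWei} J. Pan and G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).

\bibitem{Perelman} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

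\bibitem{Sormani} C. Sormani, \emph{Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups}, J. Differential Geom. 54 (2000).

\bibitem{WuYan} N. Wu and Z. Yan, \emph{Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups}, arXiv:2608.15505.

\bibitem{Yau} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. 25 (1976).

\bibitem{Ye} Z. Ye, \emph{Volume growth and asymptotic cones of manifolds with nonnegative Ricci curvature}, arXiv preprint, October 2025.

\end{thebibliography}

\end{document}
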